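\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks]{hyperref}
\usepackage[nameinlink,capitalise]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}

\newcommand{\Sid}{\operatorname{Sid}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}

\title{The Number of Generalized Sidon Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\alpha$-generalized Sidon set is a set of integers with at most $\alpha$ nontrivial solutions to $a+b=c+d$.
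For every $\alpha=o(n^3)$, we determine the logarithm of the number of such subsets of $\{1,\dots,n\}$ up to a factor $1+o(1)$.
The number is $5^{(1/2+o(1))\sqrt n}$ until $\alpha$ reaches $\mu n/(\log_5 n)^4$, where $\mu\approx0.5746$ is the constant of the $L^2$ autoconvolution inequality. Beyond that point it is governed by random sets.
In particular, this proves the conjecture of Balogh and Li that the number is $2^{\Theta(\sqrt n)}$ when $\alpha=\Theta(n/\log^4n)$.

The proof builds on Seth's containers for sparse subgraphs, which are allowed to miss a controlled part of the set they describe.
We prove a container lemma of this kind in which the bound on the missed part has no logarithmic loss and has the leading constant that the count requires.
\end{abstract}

\section{Introduction}

A \emph{Sidon 4-tuple} in a set $A$ of integers is an ordered tuple $(a,b,c,d)\in A^4$ with $a+b=c+d$ and $\{a,b\}\cap\{c,d\}=\emptyset$.
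We write $Q(A)$ for the number of these tuples.
The set $A$ is a \emph{Sidon set} if $Q(A)=0$, and an \emph{$\alpha$-generalized Sidon set} if $Q(A)\le\alpha$.
Let $\Sid(n,\alpha)$ be the number of $\alpha$-generalized Sidon subsets of $[n]=\{1,\dots,n\}$.

The largest Sidon subset of $[n]$ has $(1+o(1))\sqrt n$ elements \cite{ET41,Singer}, and Cameron and Erd\H{o}s \cite{CE90} asked how many Sidon subsets there are.
Kohayakawa, Lee, R\"odl and Samotij \cite{KLRS} proved that $\Sid(n,0)\le2^{(6.442+o(1))\sqrt n}$, using the graph containers of Kleitman and Winston \cite{KW82}.
Saxton and Thomason \cite{ST15,ST16} gave another proof that the exponent is $O(\sqrt n)$. They also constructed $2^{(\kappa-o(1))\sqrt n}$ Sidon sets, where\footnote{We use $\log$ for the logarithm to base $2$ and $\ln$ for the natural logarithm.}
\[
\kappa=\tfrac12\log5=1.1609\ldots.
\]

Balogh and Li \cite{BL21} asked how large $\alpha$ can be before $\Sid(n,\alpha)$ ceases to be $2^{\Theta(\sqrt n)}$.
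A random set of size $s$ has $\Theta(s^4/n)$ Sidon 4-tuples, so this has certainly happened when $\alpha\gg n/\log^4n$.
They proved that $\Sid(n,\alpha)=2^{\Theta(\sqrt n)}$ for $\alpha=O(n/\log^5n)$, and conjectured that the same holds for $\alpha=\Theta(n/\log^4n)$.
At $\alpha=n/\log^4n$ they obtained the conjectured bound under additional restrictions, for example for sets whose size is not between $\sqrt n/\log n$ and $\sqrt{n/\log n}$.
We know of no later improvement.
The problem does not reduce to counting Sidon sets by deleting an element from each tuple, since here $\alpha$ is nearly the square of the size of the set.

\subsection{An Asymptotic Count}

Our result involves the constant
\[
\mu=\inf\Big\{\|f*f\|_2^2 : f\in L^2[0,1],\ f\ge0,\ \textstyle\int f=1\Big\}.
\]
White \cite{White} showed that $\mu\approx0.5746$.
We only use the bounds $1/2\le\mu\le2/3$, which come from the Cauchy--Schwarz inequality and from $f=1$.
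Throughout the paper we put
\[
\sigma=(\alpha n/\mu)^{1/4}.
\]
This is the largest size at which a random set, drawn from a suitable fixed density, has about $\alpha$ Sidon 4-tuples.

\begin{restatable}{theorem}{thmMain}\label{thm:main}
If $0\le\alpha=o(n^3)$, then
\[
\log\Sid(n,\alpha)=(1+o(1))\max\big\{\kappa\sqrt n,\ \sigma\log(n/\sigma)\big\},
\]
where the second term is $0$ when $\alpha=0$.
\end{restatable}

The two terms are equal at $\sigma\sim\sqrt n/\log_5n$. Substituting gives the conjecture of Balogh and Li, with the exact exponent and the exact location of the transition.

\begin{corollary}\label{cor:BL}
If $\lambda\ge0$ is fixed and $\alpha=\lambda\mu n/(\log_5n)^4$, then
\[
\Sid(n,\alpha)=5^{\left(\max\{1,\lambda^{1/4}\}+o(1)\right)\sqrt n/2}.
\]
In particular, $\Sid(n,\alpha)=2^{\Theta(\sqrt n)}$ whenever $\alpha=O(n/\log^4n)$.
\end{corollary}

Thus, to first order in the exponent, nothing is gained by allowing up to $\mu n/(\log_5n)^4$ tuples.
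Nothing is gained by mixing a structured set with a random one either, since \cref{thm:main} has a maximum where one might have expected a sum.

At $\alpha=0$, the theorem says that the construction of Saxton and Thomason is asymptotically optimal.
We make no claim of priority for that special case, because our treatment of it borrows from recent work of Yang \cite{Yang} (see \cref{sect:introSmall}).
The analogous problem for $B_h$-sets with $h\ge3$ is not addressed here.

\subsection{Main Technique: Containers That Miss Few Vertices}

Given $U\subseteq A$, join two integers when their difference lies in $U-U$.
If $A$ is a Sidon set then $A\setminus U$ is independent in this graph, and this is how containers enter the argument of \cite{KLRS}.
If $A$ is only a generalized Sidon set then $A\setminus U$ is merely sparse.
In the critical range, its density is only a constant factor below that of the whole graph.

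The container theorems of Saxton and Thomason \cite{ST15} and of Nenadov \cite{Nen24} allow some edges. The first needs a much smaller edge count than we have, and the second needs a bound on the maximum degree.
We follow instead an idea that Seth \cite{Seth} introduced for tolerant property testing.
A container for a sparse set $J$ should be allowed to miss part of $J$, and this loss should be balanced against the shrinking of the container.
Seth shows that if $J$ is $\ell$ times sparser than every large set, then the missed fraction is at most $1/\sqrt\ell$ times a polylogarithmic factor.
In our problem a missed element costs about $\frac12\log n$ bits.
The conjecture therefore leaves no room for the polylogarithmic factor, and \cref{thm:main} leaves no room for a constant factor.

\begin{definition}
An \emph{$m$-bounded weighted graph} on a finite set $V$ is a symmetric function $\omega:V\times V\to[0,m]$.
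For $w,v:V\to\mathbb R$ let $\omega(w,v)=\sum_{x,y}\omega(x,y)w(x)v(y)$ and $\omega(w)=\omega(w,w)$.
For $J\subseteq V$ let $\omega(J)=\omega(1_J)$.
Given a partition $V=V_1\cup\dots\cup V_M$ and a vector $\bb=(b_1,\dots,b_M)$ of nonnegative reals, a \emph{$(\beta,\bb)$-weighting} is a function $w:V\to[0,\beta]$ with $\sum_{x\in V_k}w(x)=b_k$ for all $k$.
\end{definition}

\begin{restatable}{lemma}{lemGCL}\label{lem:GCL}
Let $\omega$ be an $m$-bounded weighted graph on $V=V_1\cup\dots\cup V_M$, and let $\bb$ have total $b=\sum_kb_k>0$.
Let $m,\beta,s>0$, $h\ge0$ and $0<\epsilon\le1/2$, and let $t$ be a positive integer.
Suppose that every $(\beta,\bb)$-weighting $w$ satisfies
\[
(1-\epsilon)\,\omega(w)>h+\frac{bsm}{2\epsilon t}\ln\frac{\beta|V|}{b}.
\]
Then there is a map $T\mapsto C(T)\subseteq V$, defined on multisets $T$ of at most $t$ vertices, such that:
\begin{enumerate}
\item $|C(T)|\le b/\beta$ for every $T$;
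\item for every $J\subseteq V$ with $|J|\le s$ and $\omega(J)\le h$, there are a multiset $T$ of at most $t$ vertices of $J$ and an index $k$ with $|(J\cap V_k)\setminus C(T)|<b_k$.
\end{enumerate}
\end{restatable}

We call $T$ the fingerprint and $C(T)$ the container.
For comparison with \cite{Seth}, take $M=1$ and suppose that $J$ is $\ell$ times sparser than every weighting.
For large enough $t$, the container then misses at most $(1+O(\epsilon))|J|/\sqrt\ell$ vertices of $J$.
The logarithm affects only the size of the fingerprint.
Seth's lemma also has a finer trade-off between the sizes of fingerprint and container, which ours lacks and which we do not need.
The partition is there to control where in $[n]$ the missed elements lie, and this is how $\mu$ appears.

\subsection{Counting Inside a Small Container}\label{sect:introSmall}

Repeated use of \cref{lem:GCL} confines almost all of a generalized Sidon set to a container of size $O(\sqrt n)$.
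That would suffice for the conjecture.
The constant $\kappa$ comes from the next lemma.

\begin{restatable}{lemma}{lemSmall}\label{lem:small}
Fix $K\ge1$ and let $\alpha=o(n)$.
Every $Y\subseteq[n]$ with $|Y|\le K\sqrt n$ has at most $2^{(\kappa+o(1))\sqrt n}$ subsets $A$ with $Q(A)\le\alpha$, where the $o(1)$ is uniform in $Y$.
\end{restatable}

Two devices in its proof are taken from Yang's containers with deferred constraints \cite{Yang}.
The first is to divide a container into small parts, each of which supplies at most one element.
The second is to weight each part by a power of its size, which Yang does in a K\H{o}v\'ari--S\'os--Tur\'an setting.
We construct our parts directly, from popular sums and differences, and use no result of \cite{Yang}.

\section{Preliminaries}

\paragraph{Notation.}
For $A\subseteq\mathbb Z$, let $r_A(d)$ and $r^+_A(d)$ count the pairs $(a,a')\in A^2$ with $a-a'=d$ and with $a+a'=d$, respectively.
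The additive energy is $E(A)=\sum_dr_A(d)^2=\sum_dr^+_A(d)^2$.
Counting the trivial solutions gives
\begin{equation}\label{eq:Q}
Q(A)=E(A)-2|A|^2+|A|=\sum_{d\ne0}r_A(d)\big(r_A(d)-1\big).
\end{equation}
Hence $r_A(d)\le1+\sqrt{Q(A)}$ for $d\neq0$.
Also $r_A^+(d)(r^+_A(d)-2)\le Q(A)$, so $r^+_A(d)\le2+\sqrt{Q(A)}$.

We write $w(I)=\sum_{x\in I}w(x)$.
For $0<z\le N$, a set of size at most $N$ has at most $(eN/z)^z$ subsets of size at most $z$.
The function $z\mapsto z\log(eN/z)$ is increasing and subadditive on this range.

\paragraph{Convolution Bounds.}
Given $M$, fix a partition of $[n]$ into intervals $I_1,\dots,I_M$, each with at most $\lceil n/M\rceil$ elements.

\begin{lemma}\label{lem:conv}
Let $w$ and $v$ be probability distributions on $[n]$.
\begin{enumerate}
\item $\|w*v\|_2^2\ge1/(2n)$ and $\|w*w\|_2^2\ge\mu/n$.
\item For every $0<\epsilon\le1/2$ there is $M=M(\epsilon)$ such that if $w(I_k)=v(I_k)$ for all $k$, then $\|w*v\|_2^2\ge(1-\epsilon)\mu/n$.
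\end{enumerate}
\end{lemma}

\begin{proof}
The first bound is the Cauchy--Schwarz inequality.
For an integer $j\ge1$, let $w_j=\frac1j\sum_xw(x)1_{[x-1,x-1+j)}$, a probability density on $[0,n+j-1]$, and define $v_j$ in the same way.
The function $w_j*v_j$ is the convolution of a probability measure with the step function $\sum_y(w*v)(y)1_{[y-2,y-1)}$.
Therefore $\|w_j*v_j\|_2\le\|w*v\|_2$.
Rescaling the definition of $\mu$ gives $\|w_j*w_j\|_2^2\ge\mu/(n+j-1)$.
Taking $j=1$ and $v=w$ finishes part 1.

For part 2, take $j=\lceil\epsilon n/4\rceil$.
We can couple $w$ and $v$ so that the two points differ by at most $n/M$, and so $\|w_j-v_j\|_1\le2n/(Mj)$.
Since $\|w_j\|_2\le j^{-1/2}$, Young's inequality gives
\[
\|w*v\|_2\ge\|w_j*w_j\|_2-\|w_j\|_2\|w_j-v_j\|_1\ge\frac1{\sqrt n}\left(\sqrt{\frac{\mu}{1+\epsilon/4}}-\frac{16}{M\epsilon^{3/2}}\right).
\]
For large $M$ this is at least $\sqrt{(1-\epsilon)\mu/n}$.
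\end{proof}

If $A\subseteq[n]$ and $Q(A)\le\alpha$, then part 1 and \eqref{eq:Q} give $\mu|A|^4/n\le\alpha+2|A|^2$.
So $|A|^2(|A|^2-4n)\le\sigma^4$, which implies
\begin{equation}\label{eq:size}
|A|\le\sigma+2\sqrt n.
\end{equation}

\section{Counting Generalized Sidon Sets}

Here we deduce \cref{thm:main} from \cref{lem:small} and the following consequence of \cref{lem:GCL}, which is proved in \cref{sect:sidonContainers}.

\begin{restatable}{lemma}{lemSidon}\label{lem:sidon}
For every $0<\epsilon\le1/2$ there are $c,\gamma_0>0$ such that the following holds for all large $n$.
Let $\log^{-2}n\le\gamma\le\gamma_0$, let $\alpha\le n/\gamma$, and let $Y\subseteq[n]$ satisfy $|Y|\le e^{1/\gamma}\sqrt n$.
Then there is a family $\cC$ of at most $2^{\gamma\sqrt n}$ subsets of $Y$, each of size at most $\gamma^{-c}\sqrt n$, such that every $A\subseteq Y$ with $Q(A)\le\alpha$ has some $C\in\cC$ with
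\[
|A\setminus C|\le\gamma\sqrt n+\min\left\{(1+\epsilon)\sigma,\ \frac{4\sigma^2}{|A|}\right\}.
\]
For $A=\emptyset$ the minimum is read as its first term.
\end{restatable}

The first term of the minimum says that a set has at most about $\sigma$ elements that are expensive to describe.
The second says that a large set has far fewer.
So a small set is paid for by its missed elements and a large set by its container, and no set incurs both costs.

\thmMain*

\begin{proof}
Write $\Sigma=\sigma\log(n/\sigma)$, and note that $\sigma=o(n)$.
Fix a small $\epsilon>0$.

\paragraph{Lower bounds.}
The first construction is that of \cite{ST15,ST16}.
Take a prime $p=(1/2-o(1))\sqrt n$ with $4(p^2+p+1)\le n$.
By Singer's theorem \cite{Singer}, the cyclic group of order $p^2+p+1$ contains a Sidon set of size $p+1$.
For each of its elements, choose either one of four lifts to $[n]$ or nothing.
Every outcome is a Sidon set, so $\Sid(n,\alpha)\ge5^{p+1}=2^{(\kappa-o(1))\sqrt n}$.

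For the second construction we may assume that $\sigma\ge n^{1/3}$, since otherwise $\Sigma\le\kappa\sqrt n$.
Continuous functions are dense in $L^2$, so there is a continuous density $f$ on $[0,1]$ with $\|f*f\|_2^2\le(1+\epsilon)\mu$.
Put each $x\in[n]$ into $A$ independently with probability $(1-\epsilon)\sigma\int_{(x-1)/n}^{x/n}f$.
This probability is at most $p_0=\|f\|_\infty\sigma/n=o(1)$.
The Sidon 4-tuples with distinct entries contribute at most a Riemann sum to $\Ex Q(A)$, and the others contribute $O(n^2p_0^3)$. Thus
\[
\Ex Q(A)\le(1+o(1))(1-\epsilon)^4\frac{\sigma^4}{n}\|f*f\|_2^2+O(\sigma^3/n)\le(1-\epsilon)\alpha.
\]
By the inequalities of Markov and Chebyshev, with probability at least $\epsilon/2$ we have both $Q(A)\le\alpha$ and $|A|\ge(1-2\epsilon)\sigma$.
Each set of this size has probability at most $p_0^{(1-2\epsilon)\sigma}$.
Hence $\log\Sid(n,\alpha)\ge(1-2\epsilon-o(1))\Sigma$.

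\paragraph{Upper bound for large $\alpha$.}
If $\sigma\ge2\sqrt n/\epsilon$, then by \eqref{eq:size} all our sets have size at most $(1+\epsilon)\sigma$.
There are at most $2^{(1+2\epsilon)\Sigma}$ such sets.
From now on assume that $\sigma<2\sqrt n/\epsilon$, so that $\alpha=O(n)$ and all our sets have size $O(\sqrt n)$.

Apply \cref{lem:sidon} with $Y=[n]$ and $\gamma=\log^{-2}n$.
We describe $A$ by giving $C$, $A\setminus C$ and $A\cap C$.
There are $2^{o(\sqrt n)}$ choices of $C$.
Since $|A\setminus C|\le(1+\epsilon)\sigma+\sqrt n/\log^2n$, there are at most $2^{(1+2\epsilon)\Sigma+o(\sqrt n)}$ choices of $A\setminus C$.
So for $0<s=O(\sqrt n)$, the logarithm of the number of our sets with $|A|\le s$ is at most
\begin{equation}\label{eq:smallSets}
(1+2\epsilon)\Sigma+o(\sqrt n)+s\log\frac{e\sqrt n\log^{2c}n}{s}.
\end{equation}
If $\sigma\ge\sqrt n/\log^{3/4}n$, then $\Sigma=\Omega(\sqrt n\log^{1/4}n)$, while the last term of \eqref{eq:smallSets} is $O(\sqrt n\log\log n)$.
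This proves the upper bound in that range.

\paragraph{Upper bound for small $\alpha$.}
Now suppose that $\sigma<\sqrt n/\log^{3/4}n$, so that $\alpha=o(n)$.
Let $s_0=\sqrt n/(\log\log n)^2$.
By \eqref{eq:smallSets}, at most $2^{(1+2\epsilon)\Sigma+o(\sqrt n)}$ of our sets have $|A|\le s_0$.

For $|A|>s_0$, the second term of the minimum gives
\[
|A\setminus C|\le\frac{\sqrt n}{\log^2n}+\frac{4\sigma^2}{s_0}=o\left(\frac{\sqrt n}{\log n}\right).
\]
So there are only $2^{o(\sqrt n)}$ choices of $A\setminus C$.
Let $F(K)$ be the maximum of $\log|\{A\subseteq Y:Q(A)\le\alpha\}|$ over all $Y\subseteq[n]$ with $|Y|\le K\sqrt n$.
We have shown that the number of our sets with $|A|>s_0$ is at most $2^{F(\log^{2c}n)+o(\sqrt n)}$.

Let $K_0$ be a large constant depending on $\epsilon$, and suppose that $K_0\le K\le\log^{2c}n$.
Apply \cref{lem:sidon} to a set $Y$ of size at most $K\sqrt n$, with $\gamma=\log^{-2}K$.
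The containers have size at most $\sqrt n\log^{2c}K\le\sqrt{Kn}$.
Since $\log K=O(\log\log n)$, we have $\sigma\le\gamma\sqrt n$.
So at most $3\gamma\sqrt n$ elements of $A$ are missed, and they lie in $Y$.
Therefore
\[
F(K)\le F(\sqrt K)+\gamma\sqrt n+3\gamma\sqrt n\log\frac{eK}{3\gamma}\le F(\sqrt K)+\frac{7\sqrt n}{\log K}.
\]
Iterate this until $K<K_0$.
The error terms form a geometric series, so
\[
F(\log^{2c}n)\le F(K_0)+\frac{14\sqrt n}{\log K_0}\le F(K_0)+\epsilon\sqrt n.
\]
By \cref{lem:small}, $F(K_0)\le(\kappa+o(1))\sqrt n$.
Adding the counts for $|A|\le s_0$ and $|A|>s_0$ gives
\[
\log\Sid(n,\alpha)\le\max\big\{(1+2\epsilon)\Sigma,\ (\kappa+\epsilon)\sqrt n\big\}+o(\sqrt n).
\]
Since $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\begin{remark}
The proof also shows that the typical set changes at the transition in \cref{cor:BL}.
For $\lambda<1$ almost all $\alpha$-generalized Sidon sets have more than $s_0$ elements.
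For $\lambda>1$ almost all have at most $s_0$ elements.
Thus allowing more tuples makes the typical set smaller.
\end{remark}

\section{Containers for Sparse Subgraphs}

This section contains the proofs of \cref{lem:GCL,lem:sidon}.

\subsection{Proof Overview}

Seth's algorithm \cite{Seth} shrinks a container by two separate operations.
One removes the neighbours of a vertex of $J$, and the other removes vertices of high degree in the container.
Each step sacrifices some of $J$, and these losses accumulate over the scales through which the container passes.

We keep both operations but perform them at once.
The fingerprint is a sample of $J$, which gives an estimate $g_T(x)$ of the degree of each vertex $x$ into $J$, as in \cite{GGR}.
We then choose a weighting $w$ minimizing, up to a factor $1-\epsilon$ in the first term,
\[
\tfrac12\omega(w)+\langle w,g_T\rangle.
\]
The second term pushes weight away from the neighbours of $J$, and the first pushes it away from vertices of high degree.
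The container consists of the vertices at which $w$ reaches its cap $\beta$.

If too much of $J$ lies outside the container, then we are free to move $w$ slightly towards that part of $J$.
This is a variation in the style of Motzkin and Straus \cite{MS65}.
The derivative counts the edges between $w$ and $J$ twice, with opposite signs.
After these cancel, what remains says that $J$ has almost as many edges as $w$, contrary to the hypothesis.

\subsection{The Container Procedure}

Fix the data of \cref{lem:GCL}.
\cref{alg:container} defines the container of a fingerprint $T$, and makes no reference to $J$.

\begin{algorithm}[ht]
\caption{\textsc{Container from a Fingerprint}}\label{alg:container}
\KwIn{A multiset $T$ of at most $t$ vertices}
\If{$\beta|V_k|<b_k$ for some $k$}{Return $V_k$ for the least such $k$\;}
$g_T(x)\gets\frac st\sum_{y\in T}\omega(x,y)$ for all $x\in V$\;
$w\gets$ a $(\beta,\bb)$-weighting minimizing $\Phi_T(w)=\frac{1-\epsilon}2\,\omega(w)+\langle w,g_T\rangle$\;
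Return $\{x\in V:w(x)=\beta\}$\;
\end{algorithm}

If the first condition does not apply, the weightings form a nonempty compact set, so a minimizer exists.
We fix one minimizer for each $T$.
Convexity of $\Phi_T$ is not needed.

\subsection{Proof of the Container Lemma}

\lemGCL*

\begin{proof}
If the procedure returns a part $V_k$, then $|V_k|<b/\beta$ and $|(J\cap V_k)\setminus C(T)|=0<b_k$, so both conclusions hold.
Assume that it does not.
The first conclusion holds because $w$ has total weight $b$.

Let $J$ be as in the second conclusion, and let $g(x)=\sum_{y\in J}\omega(x,y)$.
Form $T$ by $t$ independent trials.
Each trial selects any given vertex of $J$ with probability $1/s$, and selects nothing with the remaining probability.
Then $g_T(x)$ has mean $g(x)$ and is a sum of $t$ independent variables with values in $[0,sm/t]$.

Put $\lambda=2\epsilon t/(sm)$.
For $0\le X\le sm/t$ we have
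\[
e^{-\lambda X}\le1-\lambda X+\lambda^2X^2/2\le1-(1-\epsilon)\lambda X.
\]
Hence $Z(x)=(1-\epsilon)g(x)-g_T(x)$ satisfies $\Ex e^{\lambda Z(x)}\le1$.
By linearity of expectation and concavity of the logarithm, some outcome $T$ satisfies
\begin{equation}\label{eq:goodT}
\sum_{x\in J}g_T(x)+\frac b\lambda\ln\Big(\frac\beta b\sum_{x\in V}e^{\lambda Z(x)}\Big)\le\omega(J)+\frac b\lambda\ln\frac{\beta|V|}b.
\end{equation}
Fix this $T$, and let $w$ be its minimizer.
Since $w/b$ is a probability distribution bounded by $\beta/b$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\langle w,Z\rangle\le\frac b\lambda\ln\Big(\frac\beta b\sum_{x\in V}e^{\lambda Z(x)}\Big).
\end{equation}

Suppose that $|(J\cap V_k)\setminus C(T)|\ge b_k$ for every $k$.
Then there is $\nu:V\to[0,1]$, supported on $J\setminus C(T)$, with $\nu(V_k)=b_k$ for every $k$.
We have $w<\beta$ on the support of $\nu$, so $(1-\tau)w+\tau\nu$ is a $(\beta,\bb)$-weighting for all small $\tau>0$.
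The derivative of $\Phi_T$ in this direction is therefore nonnegative:
\[
(1-\epsilon)\,\omega(w,\nu-w)+\langle\nu-w,g_T\rangle\ge0.
\]
Since $\nu\le1_J$, we have $\omega(w,\nu)\le\langle w,g\rangle$ and $\langle\nu,g_T\rangle\le\sum_{x\in J}g_T(x)$.
Using \eqref{eq:jensen} and then \eqref{eq:goodT},
\[
(1-\epsilon)\,\omega(w)\le\langle w,Z\rangle+\sum_{x\in J}g_T(x)\le h+\frac{bsm}{2\epsilon t}\ln\frac{\beta|V|}b.
\]
This contradicts the hypothesis.
\end{proof}

\subsection{Containers for Generalized Sidon Sets}\label{sect:sidonContainers}

To obtain the constant $\mu$, we need the set $U$ that defines the graph to be spread over $I_1,\dots,I_M$ in the same proportions as the missed elements.
Those proportions are not known until the container has been built.
We therefore build a container for every possible choice of proportions and take the union.

\lemSidon*

\begin{proof}
Let $M=M(\epsilon)$ be given by \cref{lem:conv}, and let $\gamma_0$ be sufficiently small in terms of $\epsilon$ and $M$.
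Put
\[
q=\gamma^{3M+4},\qquad\delta=q^3.
\]
Every fixed power of $\gamma$ is $n^{-o(1)}$.
In particular, we can fix $\Delta$ between $\gamma\sqrt n/(4M)$ and $\gamma\sqrt n/(2M)$ such that $q\Delta$ is an integer.
Let $A\subseteq Y$ satisfy $Q(A)\le\alpha$.
By \eqref{eq:size}, $|A|\le\sqrt n/\gamma$.

\paragraph{The tests.}
A \emph{test} consists of a partition of $Y$, a vector $\bb$, and the number $u_k$ of elements of $A$ to be sampled from the $k$th part.
We run the following tests.
\begin{itemize}
\item[(I)] The parts are $V_k=Y\cap I_k$. There is one test for each $\bb\in(\Delta\mathbb Z)^M$ with $0\le b_k\le|A\cap I_k|$ for all $k$ and with total $b\ge(1+\epsilon)\sigma+\gamma\sqrt n/2$. We take $u_k=qb_k$.
\item[(II)] The only part is $V_1=Y$. We take $b=b_1=4\sigma^2/|A|+\gamma\sqrt n$ and $u_1=\lfloor q|A|\rfloor$. This test is run only if $A\neq\emptyset$ and $b\le|A|$.
\end{itemize}
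Once $|A|$ is given, all tests come from a fixed list of length at most $(4M/\gamma^2+1)^M+1\le\gamma^{-3M}$.
In every test, $\delta\sqrt n\le b\le\sqrt n/\delta$ and $u_k\le q|A\cap V_k|$.

Fix a test.
Choose $U\subseteq A$ by taking $u_k$ elements uniformly from each $A\cap V_k$, independently for different $k$.
Any two distinct elements both lie in $U$ with probability at most $q^2$.
If $x\ne y$ lie in $A\setminus U$, and $a,a'\in U$ satisfy $x-y=a-a'$, then $(x,a',y,a)$ is a Sidon 4-tuple of $A$ whose second and fourth entries lie in $U$.
By averaging, we can fix $U$ so that $J=A\setminus U$ satisfies
\begin{equation}\label{eq:sparseJ}
\sum_{\substack{x,y\in J\\x\ne y}}r_U(x-y)\le q^2\alpha.
\end{equation}

\paragraph{Every weighting is dense.}
We claim that every $w:Y\to[0,\infty)$ with $w(V_k)=b_k$ for all $k$ satisfies
\begin{equation}\label{eq:dense}
(1-\epsilon)\|w*1_U\|_2^2>q^2\alpha+\delta n.
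\end{equation}
In a test of type (I), part 2 of \cref{lem:conv} applies to $w/b$ and $1_U/(qb)$.
So the left side is at least
\[
(1-\epsilon)^2\frac{\mu q^2b^4}n\ge(1-\epsilon)^2\frac{\mu q^2}n\left((1+\epsilon)^4\sigma^4+\frac{\gamma^4n^2}{16}\right)\ge q^2\alpha+\frac{q^2\gamma^4n}{128}.
\]
In the test of type (II), we have $|A|\ge\gamma\sqrt n$, so $|U|\ge q|A|/2$ and $b|A|\ge4\sigma^2+\gamma^2n$.
By part 1 of \cref{lem:conv}, the left side is at least
\[
\frac{b^2|U|^2}{4n}\ge\frac{q^2(4\sigma^2+\gamma^2n)^2}{16n}\ge q^2\alpha+\frac{q^2\gamma^4n}{16}.
\]
Since $\delta<q^2\gamma^4/128$, the claim holds in both cases.

\paragraph{Applying the container lemma.}
Set
\[
m=\lfloor\delta^6\sqrt n\rfloor,\qquad\beta=\delta^{10},\qquad s=\sqrt n/\delta,\qquad t=\lceil\delta\sqrt n\rceil,\qquad h=q^2\alpha.
\]
For $x,y\in Y$, let $\omega(x,y)=r_U(x-y)$ if $x\ne y$ and $r_U(x-y)\le m$, and let $\omega(x,y)=0$ otherwise.
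By \eqref{eq:sparseJ}, $\omega(J)\le h$.

By \eqref{eq:Q}, the sum of $r_U(d)$ over the omitted differences $d$ is at most $|U|+Q(U)/m$. This is at most $3\sqrt n/\delta^7$.
Moreover, $\|w*1_U\|_2^2=\sum_{x,y}r_U(x-y)w(x)w(y)$.
So every $(\beta,\bb)$-weighting satisfies
\[
\omega(w)\ge\|w*1_U\|_2^2-\beta b\cdot\frac{3\sqrt n}{\delta^7}\ge\|w*1_U\|_2^2-\frac{\delta n}2.
\]
Also $\ln(\beta|Y|/b)\le1/\delta$, so
\[
\frac{bsm}{2\epsilon t}\ln\frac{\beta|Y|}b\le\frac{\delta^2n}{2\epsilon}\le\frac{\delta n}2.
\]
Together with \eqref{eq:dense}, these two bounds verify the hypothesis of \cref{lem:GCL}.
We obtain a fingerprint $T$ with $|C(T)|\le\delta^{-11}\sqrt n$ such that
\begin{equation}\label{eq:testOutcome}
\big|(A\cap V_k)\setminus(U\cup C(T))\big|<b_k\quad\text{for some }k.
\end{equation}
The set $U\cup C(T)$ is determined by the test, $U$ and $T$.

\paragraph{The union of the containers.}
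Let $C$ be the union of the sets $U\cup C(T)$ over all tests that were run.
Then $|C|\le\gamma^{-3M}(1+\delta^{-11})\sqrt n\le\gamma^{-c}\sqrt n$ for some $c=c(\epsilon)$.

If $A\ne\emptyset$, then $|A\setminus C|\le4\sigma^2/|A|+\gamma\sqrt n$.
This follows from \eqref{eq:testOutcome} if test (II) was run, and is trivial if it was not.

Suppose next that $|A\setminus C|>(1+\epsilon)\sigma+\gamma\sqrt n$.
Let $b_k$ be $|(A\cap I_k)\setminus C|$ rounded down to a multiple of $\Delta$.
The rounding loses at most $M\Delta\le\gamma\sqrt n/2$ in total, so the type (I) test for this $\bb$ was run.
But then \eqref{eq:testOutcome} contradicts the definition of $\bb$.
This proves the bound on $|A\setminus C|$.

Finally, we count the sets $C$ that can arise.
Each $U$ and each $T$ is a multiset of at most $z=\lceil q\sqrt n/\gamma\rceil$ elements of $Y$.
The number of such multisets is
\[
\binom{|Y|+z}{z}\le\big(e(1+e^{1/\gamma}/q)\big)^z\le2^{2z/\gamma}.
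\]
To specify $C$, we give $|A|$ and, for each test on the list, either the pair $(U,T)$ or the fact that the test was not run.
Therefore
\[
\log|\cC|\le\log(n+1)+\gamma^{-3M}\cdot\frac{5z}\gamma\le\log(n+1)+10\gamma^2\sqrt n\le\gamma\sqrt n.\qedhere
\]
\end{proof}

\section{Generalized Sidon Sets in a Small Container}

It remains to prove \cref{lem:small}.
We first pass to a ground set in which only boundedly many sums and differences are popular.
The solutions of $x_1+x_2=x_3+x_4$ that avoid the popular values form a hypergraph with small codegrees, so we can find containers that span few of them.
The popular values divide each container into small parts, and a generalized Sidon set can rarely use a part twice.
The argument of Erd\H{o}s and Tur\'an \cite{ET41} then bounds the sum of the square roots of the part sizes.

We begin with the containers.
In this dense regime, statements of the following kind are available from \cite{ST15}.
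There is a short direct proof when the container may miss a few elements, so we include it.

\begin{lemma}\label{lem:hyper}
For every $\rho>0$ there is $0<\tau\le\rho$ with the following property.
Let $|V|\le N$, and let $\cH\subseteq V^4$ consist of tuples with distinct entries.
Suppose that prescribing the entries in any two positions leaves at most $\tau N$ tuples of $\cH$.
Then there is a family of at most $2^{\rho N}$ sets $C\subseteq V$, each with $|\cH\cap C^4|\le\rho N^2$, such that every $A\subseteq V$ with $|\cH\cap A^4|\le\tau N^2$ has $|A\setminus C|\le\rho N$ for some $C$ in the family.
\end{lemma}

\begin{proof}
Choose $0<p<1/4$ with $48p\log(e/(4p))\le\rho$.
Suppose that at most $\eta N^2$ tuples of $\cH$ lie in $X_1\times X_2\times X_3\times X_4$.
We show how to replace $X_1$ by a set with a short description.

Let $S$ contain each vertex independently with probability $p$.
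Let $g(x)$ count the tuples of $\cH$ in $\{x\}\times X_2\times X_3\times X_4$.
Let $\tilde g(x)$ be $p^{-3}$ times the number of these whose last three entries lie in $S$.
Then $\Ex\tilde g(x)=g(x)$.
Each of these tuples shares a vertex other than $x$ with at most $9\tau N$ of them, so $\operatorname{Var}\tilde g(x)\le9p^{-3}\tau Ng(x)$.

Let $C_1=\{x\in V:\tilde g(x)\le\sqrt\eta N\}$.
Markov's inequality gives $\Ex|X_1\setminus C_1|\le\sqrt\eta N$.
If $g(x)>2\sqrt\eta N$, then Chebyshev's inequality gives $g(x)\Pr[x\in C_1]\le36p^{-3}\tau N$.
Hence $\Ex\sum_{x\in C_1}g(x)\le(2\sqrt\eta+36p^{-3}\tau)N^2$.
By three more uses of Markov's inequality, some $S$ satisfies
\[
|S|\le4pN,\qquad|X_1\setminus C_1|\le4\sqrt\eta N,\qquad|\cH\cap(C_1\times X_2\times X_3\times X_4)|\le(8\sqrt\eta+144p^{-3}\tau)N^2.
\]
The set $C_1$ is determined by $X_2\cap S$, $X_3\cap S$ and $X_4\cap S$.

Start with $X_1=\dots=X_4=A$ and make this replacement in each of the four positions in turn.
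The successive values of $\eta$ are $\eta_0=\tau$ and $\eta_{i+1}=8\sqrt{\eta_i}+144p^{-3}\tau$.
Let $C=C_1\cap\dots\cap C_4$.
Then $|\cH\cap C^4|\le\eta_4N^2$ and $|A\setminus C|\le4N\sum_{i=0}^3\sqrt{\eta_i}$.
All the $\eta_i$ tend to $0$ with $\tau$, so these bounds are as required when $\tau$ is small.
The set $C$ is determined by twelve sets of size at most $4pN$, so there are at most $2^{\rho N}$ possibilities for it.
\end{proof}

\lemSmall*

\begin{proof}
Fix $0<\epsilon<1$ and put $N=K\sqrt n$.
Choose $0<\rho<1/4$ so that
\begin{equation}\label{eq:rho}
3\rho K^2\le\epsilon^2\qquad\text{and}\qquad K\big(\rho+4\rho\log(e/(4\rho))\big)\le\epsilon.
\end{equation}
Let $\tau$ be given by \cref{lem:hyper}, and let $\Lambda=(11/\rho)^4$.
Implied constants may depend on these parameters.
Throughout, $A\subseteq Y$ satisfies $Q(A)\le\alpha$, so $E(A)\le3N^2$ for large $n$.
We will discard at most $\rho N$ elements of $A$ on each of four occasions.

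\paragraph{Bounding the energy.}
Fix a subset $V\subseteq Y$ that is maximal under inclusion subject to $E(V)\le\Lambda N|V|$.
Adding any $x\in Y\setminus V$ to $V$ raises the energy by more than $\Lambda N$.
At most $6N$ of the new solutions use $x$ more than once.
Hence
\[
D(x)=|\{(x_2,x_3,x_4)\in V^3:x+x_2=x_3+x_4\}|\ge\frac{(\Lambda-6)N}4\ge\frac{\Lambda N}8.
\]
On the other hand, H\"older's inequality for Fourier transforms gives
\[
\sum_{x\in A}D(x)\le\int_0^1|\widehat{1_A}|\,|\widehat{1_V}|^3\le E(A)^{1/4}E(V)^{3/4}\le3^{1/4}\Lambda^{3/4}N^2.
\]
So $|A\setminus V|\le11\Lambda^{-1/4}N=\rho N$, and we discard these elements.

\paragraph{Choosing a container.}
Let $P$ consist of $0$ and of $\pm d$ for every $d$ with $r_V(d)\ge\tau N$ or $r_V^+(d)\ge\tau N$.
Since $E(V)\le\Lambda N^2$, we have $|P|\le1+4\Lambda/\tau^2$.
Call a solution of $x_1+x_2=x_3+x_4$ in $V$ \emph{generic} if none of
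\[
x_1+x_2,\qquad x_1-x_3,\qquad x_1-x_4
\]
lies in $P$.
The entries in any two positions determine one of these three quantities, so they extend to at most $\tau N$ generic solutions.
A generic solution with a repeated entry has $x_1=x_2$ or $x_3=x_4$, so there are at most $2\tau N^2$ of these.

Let $\cH$ be the set of generic solutions with distinct entries.
These are Sidon 4-tuples, so $|\cH\cap A^4|\le\alpha\le\tau N^2$.
By \cref{lem:hyper}, after discarding at most $\rho N$ further elements, $A$ lies in one of at most $2^{\rho N}$ sets $C\subseteq V$.
By \eqref{eq:rho}, each such $C$ contains at most $(\rho+2\tau)N^2\le\epsilon^2n$ generic solutions.
Fix one of these containers.

\paragraph{Dividing the container into parts.}
Join distinct $x,y\in C$ if $x-y\in P$ or $x+y\in P$.
Let $P_j$ be the set of sums of $j$ elements of $P$, so that $|P_j|\le(j+1)^{|P|}$.
Every vertex within distance $j$ of $x$ has the form $\pm x+d$ with $d\in P_j$.
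So a ball of radius $j$, in any induced subgraph, has at most $2(j+1)^{|P|}$ vertices.
Choose a constant $\ell$ with $(1+\rho)^\ell>2(\ell+1)^{|P|}$.

We now use the standard ball-growing procedure \cite{Awe85}.
Pick a vertex of the remaining graph, and let $B_j$ be the ball of radius $j$ around it in that graph.
By the choice of $\ell$, some $j<\ell$ has $|B_{j+1}|\le(1+\rho)|B_j|$.
Make $B_j$ a \emph{part}, delete $B_{j+1}$ from the graph, and repeat.
This produces disjoint parts, depending only on $C$ and $P$, with the following properties.
\begin{enumerate}
\item[(a)] All but at most $\rho N$ elements of $C$ lie in a part.
\item[(b)] No edge joins two different parts.
\item[(c)] Every part has size $O(1)$. If $x$ and $y$ lie in the same part, then $x-y\in P_{2\ell}$ or $x+y\in P_{2\ell}$.
\end{enumerate}
Discard the elements of $A$ that lie in no part.
By (c) and the bounds following \eqref{eq:Q}, at most $|P_{2\ell}|(3+2\sqrt\alpha)=o(N)$ pairs of distinct elements of $A$ share a part.
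So after a fourth discard of at most $\rho N$ elements, $A$ meets each part at most once.

For every positive integer $k$ we have $\log(1+k)\le\kappa\sqrt k$.
This is checked directly for $k\le4$, with equality at $k=4$, and $\log(1+k)/\sqrt k$ is decreasing for $k\ge4$.
The number of possibilities for what remains of $A$ is therefore at most
\begin{equation}\label{eq:transversals}
\prod_B(1+|B|)\le2^{\kappa S},\qquad\text{where }S=\sum_B\sqrt{|B|}
\end{equation}
and $B$ ranges over the parts.

\paragraph{Bounding $S$.}
Write $B(x)$ for the part containing $x$.
Let $f(x)=|B(x)|^{-1/2}$ if $x$ lies in a part, and $f(x)=0$ otherwise, so that $\sum_xf(x)=S$.
Put $R(d)=\sum_{x-y=d}f(x)f(y)$.

Let $X$ be the set of $d$ such that $d\in P$, or such that $d$ or $2d$ lies in $B-B$ for some part $B$.
By (c), $|X|=O(N)$.
Since $f\le1_V$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:exceptional}
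\sum_{d\in X}R(d)\le\sqrt{|X|\,E(V)}=O(N^{3/2})=o(n).
\end{equation}

Now let $d\notin X$, and consider the pairs $(x,y)$ of elements of parts with $x-y=d$.
The \emph{type} of such a pair is the unordered pair $\{B(x),B(y)\}$.
These two parts are different, since $d\notin X$.
The pairs of type $\{B,B'\}$ form a matching between $B$ and $B'$.
Indeed, if $x\in B$ were in two of them, then $x-d$ and $x+d$ would both lie in $B'$, giving $2d\in B'-B'$; the same applies with $B$ and $B'$ exchanged.
So these pairs contribute at most $\min\{|B|,|B'|\}/\sqrt{|B||B'|}\le1$ to $R(d)$.
If $k_d$ types occur, it follows that
\[
R(d)\le k_d\le1+k_d(k_d-1).
\]

Let $(x,y)$ and $(x',y')$ be pairs with difference $d$ and different types.
We claim that the solution $(x,y',x',y)$ is generic.
If $x+y'=x'+y$ lay in $P$, then (b) would give $B(x)=B(y')$ and $B(x')=B(y)$.
If $x-x'=y-y'$ lay in $P$, then (b) would give $B(x)=B(x')$ and $B(y)=B(y')$.
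In either case the types would be equal.
Finally, $x-y=d\notin P$, which proves the claim.
Different choices of the two pairs give different solutions, so
\begin{equation}\label{eq:types}
\sum_{d\notin X}k_d(k_d-1)\le\epsilon^2n.
\end{equation}

Let $L=\lceil\epsilon n\rceil$.
The function $f*1_{[L]}$ has sum $LS$ and is supported on at most $n+L$ integers.
By the Cauchy--Schwarz inequality, \eqref{eq:exceptional} and \eqref{eq:types},
\[
\frac{L^2S^2}{n+L}\le\|f*1_{[L]}\|_2^2=\sum_{|d|<L}(L-|d|)R(d)\le L^2+L\big(\epsilon^2n+o(n)\big).
\]
Thus $S^2\le(1+\epsilon)^2n+o(n)$, and so $S\le(1+2\epsilon)\sqrt n$ for large $n$.

\paragraph{The count.}
The set $A$ is determined by its container, by its discarded elements (at most $4\rho N$ elements of $Y$), and by what remains.
By \eqref{eq:rho} and \eqref{eq:transversals}, the logarithm of the number of possibilities is at most
\[
\rho N+4\rho N\log\frac e{4\rho}+\kappa(1+2\epsilon)\sqrt n\le(\kappa+4\epsilon)\sqrt n.
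\]
None of the constants depends on $Y$, and $\epsilon$ was arbitrary.
\end{proof}

\end{document}
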